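# The bit complexity of distributed nonconvex optimization

Claude

*Autonomous unpublished manuscript*

**Abstract.** Each of $n$ agents knows an $L$-smooth function on $\mathbb R^d$, and they must find an $\varepsilon$-stationary point of the average, whose initial gap is at most $\Delta$. We determine, in high dimension, how many bits they must exchange, with no restriction on the algorithm or the compressor. With a shared blackboard the answer is $\Theta(\sqrt n\,d\,L\Delta/\varepsilon^2)$. On a ring it is $\Theta(n\,d\,L\Delta/\varepsilon^2)$. On an arbitrary network $G$ it is $W(G)\,d\,L\Delta/\varepsilon^2$ up to a factor polylogarithmic in $n$, where $W(G)$ is an explicit packing parameter. The same results hold for global minimization under the Polyak–Łojasiewicz condition, with $\kappa\ln(\Delta/\varepsilon)$ in place of $L\Delta/\varepsilon^2$.

## 1. Introduction

Yi, Zhang, Yang, Chai and Johansson [1] showed that distributed nonconvex optimization keeps its convergence rates when messages are compressed. Compression shortens the messages but may increase their number. They left open how the compressor and the network affect the rate, and how to choose an efficient compressor. Behind these questions lies a more basic one: what is the least total number of bits that any method can use?

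### 1.1 The problems

Agent $i\in[n]$, $n\ge2$, knows a function $f_i:\mathbb R^d\to\mathbb R$ with $L$-Lipschitz gradient. Let $f=\frac1n\sum_i f_i$ and $f^*=\inf f$, and suppose $f(0)-f^*\le\Delta$. We study the two problems of [1].

* **(S)** Find $\hat x$ with $\|\nabla f(\hat x)\|\le\varepsilon$. Put $N=L\Delta/\varepsilon^2$.
* **(PL)** Given that $\|\nabla f\|^2\ge2\mu(f-f^*)$ everywhere, find $\hat x$ with $f(\hat x)-f^*\le\varepsilon$. Put $\kappa=L/\mu$ and $N=\kappa\ln(\Delta/\varepsilon)$.

In both cases gradient descent takes $O(N)$ iterations.

The agents know the parameters, share random coins, and may compute arbitrary measurable functions of what they know. One agent must output a correct $\hat x$ with probability at least $2/3$. The *bit complexity* is the least worst-case total communication of such a protocol. We use two models.

* **Blackboard.** Everyone sees every bit written, and the board and the coins determine who writes next. This covers a parameter server whose downlink is free.
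* **Network.** The agents are the vertices of a known connected graph $G$. As in [23], an agent repeatedly uses its current knowledge to send a packet to a neighbour, to wait for the next packet from a chosen neighbour, or to halt. The packets sent therefore do not depend on timing. A packet is a word of a fixed prefix-free code, and it is also charged $2\lceil\log n\rceil$ bits for its addresses. Making addresses free would weaken our lower bound by at most a factor $O(\log n)$.

Throughout, $\log=\log_2$. The letters $c,C$, with or without subscripts, denote positive universal constants. Our standing assumption is

$$
N\ge C\sqrt n\log n\ \text{ for (S)};\qquad \kappa\ge C\sqrt n\log n\ \text{ and }\ \Delta/\varepsilon\ge\kappa^2\ \text{ for (PL)}. \tag{H}
$$

### 1.2 Results

**Theorem 1.** Assume (H) and $d\ge C(N/\sqrt n)\log(nd)$. The blackboard bit complexity of each of (S) and (PL) is
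$$\Theta(\sqrt n\,dN).$$

For a connected graph on $n$ vertices define
$$
W(G)=\max\ \frac{r\,k^{3/2}s}{n}.
$$
The maximum is over integers $k\ge2$ and $r,s\ge1$ for which $G$ contains $k$ sets of $s$ vertices at pairwise distance at least $r$.

**Theorem 2.** Assume (H) and $d\ge CN\log(nd)$. On every connected graph $G$, the bit complexity $\mathsf B$ of each of (S) and (PL) satisfies
$$
c\,W(G)\,dN\ \le\ \mathsf B\ \le\ C\min\{n,\ W(G)\log^8n\}\,dN .
$$

Singletons show that $W(G)\ge\sqrt n$. Since $ks\le n$, every term in the maximum is at most $r\sqrt k$. The theorems have the following consequences.

* **Paths and rings.** Two distant arcs give $W=\Theta(n)$, so the complexity is $\Theta(ndN)$. No method beats a constant number of bits per coordinate, per edge, per gradient-descent iteration.
* **Other graphs.** We have $W=\Theta(\sqrt n)$ on graphs of bounded diameter, and also on square grids, where $kr^2=O(n)$.
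* **The spectral gap does not determine the complexity.** A ring and two equal cliques joined by an edge both have random-walk gap $\Theta(n^{-2})$. Their complexities differ by $\sqrt n$, up to logarithms.
* **Any compressor.** Suppose, as in [1], that each agent sends one $b$-bit message to its neighbours per iteration. Then $\Omega(dN/(b\sqrt n))$ iterations are necessary on every graph, and $\Omega(dN/(b+\log n))$ on a ring.

These are worst-case, high-dimensional results. They do not settle the fixed-dimensional or the convex problem.

### 1.3 Previous results

*Upper bounds.* The algorithms of [1] and BEER [2] use $O(N)$ iterations, with constants depending on the compressor and the network. For (S), MARINA [3] sends $O(nd+\sqrt n\,dN)$ real numbers to a server. Theorem 1 shows that this is optimal among all protocols, up to the word length.

*Lower bounds for unrestricted protocols.* Tsitsiklis and Luo [4] proved a bound of order $d\log(1/\varepsilon)$ for two agents. Alistarh and Korhonen [5] obtained $nd$ times a logarithm for point-to-point communication. They noted that their technique gains nothing from a large condition number. Linear algebra and nonsmooth convex problems are treated in [6], and local search on discrete graphs in [7]. We know of no earlier unrestricted lower bound for (S) or (PL) in which $d$ multiplies a positive power of $N$.

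*Lower bounds for restricted algorithms.* Huang, Chen, Yin and Yuan [8] proved round lower bounds for zero-respecting algorithms that must use an adversarial compressor. Gruntkowska, Tyurin and Richtárik [9] and Tyurin [10, 11] proved bounds of order $dN$ transmitted coordinates, up to logarithms, for zero-respecting algorithms with input-independent sparsifiers.

*Oracle lower bounds.* Finding a solution takes $\Omega(N)$ gradient queries [12, 13], and Peng, Tang and Jia [14] recently proved $\Omega(\sqrt nN)$ for finite sums. Oracle bounds do not apply to agents that know their functions completely.

The lower bounds in both theorems are new, already for $n=2$. So are the parameter $W(G)$ and the algorithm that attains it. The blackboard upper bound is a finite-bit version of known variance reduction.

### 1.4 Idea of the lower bound

Putting $T$ hard problems in separate blocks of coordinates leaves dimension $d/T$ for each, and so gains nothing. We instead let $T$ problems use the *same* $d/2$ coordinates, one after another.

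Each problem needs $\Omega(nd)$ bits but has a short answer, called its *key*. The objective recognizes the key because it is the only common element of two privately held sets. Once a key is stored in its own small block, the shared coordinates pass to the next problem. Every approximate stationary point then contains all $T\asymp N/\sqrt n$ keys.

Short intersection certificates also occur in the Tribes function [16]. We borrow radial clipping from [12] and geometric scales for (PL) from [13]. From [14] we borrow the use of vectors of norm about $\sqrt n$ whose average has constant norm.

## 2. A communication problem

Fix $R=10^7$. Let $P$ be a maximal subset of the closed ball of radius $2R$ in $\mathbb R^D$ with pairwise distances at least $10$. Every point of that ball is within distance $10$ of $P$.

The problem $\mathrm{KEYS}(k,T,D,m)$ has $k$ players called *samplers* and one further player, Bob. For each $t\in[T]$:

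* sampler $i$ holds $X_{t,i}\in\mathbb R^D$ with $\|X_{t,i}\|\le3R\sqrt k$;
* all samplers hold the same set $A_t\subseteq[m]$;
* Bob holds a set $B_t\subseteq[m]$ and a table $Y_t:P\to[m]$.

Write $\bar X_t=\frac1k\sum_iX_{t,i}$. The promise is that there are $j_t\in[m]$ and $p_t\in P$ with
$$
A_t\cap B_t=\{j_t\},\qquad\|\bar X_t-p_t\|\le3,\qquad Y_t(p_t)=j_t .
$$
At the end, the board and the coins must determine the keys $j_1,\dots,j_T$.

**Proposition 3.** If $D\ge C_1\log(2kT)$, there is $m\le C_1kDT$ such that every blackboard protocol solving $\mathrm{KEYS}(k,T,D,m)$ with probability $3/5$ uses more than $kDT/R^4$ bits.

We use one result from communication complexity.

**Unique disjointness** [15]. Two players hold $A',B'\subseteq[h]$ with $|A'\cap B'|\le1$. Deciding whether the sets intersect, with error at most $1/3$, requires $\Omega(h)$ bits, even with shared coins.

### 2.1 A Gaussian inequality

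Distributed Gaussian mean estimation is known to be expensive [17]. We need a pointwise bound on the posterior density, strong enough to survive a union bound over side information. Put $M=DT$, and let $\varphi$ be the density of $\mathcal N(0,\frac{R^2}DI_M)$. Below, $Z$ and $Z'$ are standard Gaussian vectors in $\mathbb R^M$.

**Lemma 4.** Let $k\ge R^4$, let $S_1,\dots,S_k\subseteq\mathbb R^M$ be measurable, and put
$$\ell(\theta)=\prod_i\Pr[\theta+\sqrt{k/D}\,Z\in S_i].$$
If $\ell(\theta)\ge e^{-kM/R^4}$, then
$$
\varphi(\theta)\ell(\theta)\le e^{2M}(2\pi R^2/D)^{-M/2}\int\varphi\ell .
$$

*Proof.* For a set $S$ of positive measure, let $J(x)=-\ln\Pr[x+Z\in S]\ge0$. Let $z_0$ be the mean of $Z$ conditioned on $x+Z\in S$, and let $v$ be the trace of its conditional covariance. Differentiation gives $\operatorname{tr}\nabla^2J(x)=M-v$. For $a>0$, Jensen's inequality gives
$$
e^{-av/2}\le e^{J(x)}\,\mathbb E\,e^{-a\|Z-z_0\|^2/2}\le e^{J(x)}(1+a)^{-M/2}.
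$$
Since $\ln(1+a)\ge a-a^2/2$, we get $M-v\le aM/2+2J(x)/a$. Optimizing over $a$ yields
$$\operatorname{tr}\nabla^2J\le2\sqrt{MJ}.$$

The function $J$ grows at most quadratically, and the conditional second moment of $Z$ is $O(M+J)$. So $J$ and its first two derivatives grow polynomially, and the heat equation applies to $\Phi(s)=\mathbb EJ(x+\sqrt sZ')$. Together with Jensen's inequality it gives $\Phi'\le\sqrt{M\Phi}$. Hence
$$
\Phi(s)\le J(x)+s\sqrt{MJ(x)}+s^2M/4 .
$$

Apply this to each factor of $\ell$, rescaled to unit noise, with $s=R^2/k$. Write $\theta'=\theta+(R/\sqrt D)Z'$. By Cauchy–Schwarz,
$$
\mathbb E\ln\ell(\theta')\ge\ln\ell(\theta)-\frac{R^2}k\sqrt{Mk\ln\frac1{\ell(\theta)}}-\frac{R^4M}{4k}\ge\ln\ell(\theta)-2M .
$$
Also $\mathbb E\ln\varphi(\theta')=\ln\varphi(\theta)-M/2$. If $\nu$ is the density of $\theta'$, Jensen's inequality gives
$$
\ln\int\varphi\ell\ \ge\ \mathbb E\ln\frac{\varphi\ell}{\nu}(\theta')\ \ge\ \ln\big(\varphi(\theta)\ell(\theta)\big)-2M-\frac M2+\frac M2\ln\frac{2\pi eR^2}D .
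$$
This is the claim. ∎

### 2.2 Proof of Proposition 3

Let $\Lambda=kM/R^4$, $h=C_2kM$ and $m=4h$, where $C_2$ is a large integer. We choose $C_1$ after $C_2$. Suppose a protocol of cost at most $\Lambda$ succeeds with probability $0.6$ on every input satisfying the promise. On other inputs we stop it after $\Lambda$ bits.

**Two distributions.** Let $\mathcal O$ be a $1$-net of the ball of radius $10$ in $\mathbb R^D$, with $|\mathcal O|\le21^D$. For $a\in\{1,2\}$, define a distribution $\mathcal D_a$ by doing the following independently for each $t$.

1. Draw $\theta_t\sim\mathcal N(0,\frac{R^2}DI_D)$. Let $p_t\in P$ be nearest to $\theta_t$, and let $o_t\in\mathcal O$ be nearest to $p_t-\theta_t$.
2. Let $\xi_{t,i}=\theta_t+\sqrt{k/D}\,Z_{t,i}$, with independent standard Gaussians $Z_{t,i}$. Set $X_{t,i}=\xi_{t,i}+o_t$, replaced by $0$ if its norm exceeds $3R\sqrt k$.
3. Draw $(A_t,B_t,j_t)$ uniformly subject to $|A_t|=|B_t|=h+1$, $|A_t\cap B_t|=a$ and $j_t\in A_t\cap B_t$.
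4. Set $Y_t(p_t)=j_t$. Draw the other entries of $Y_t$ independently and uniformly from $[m]$.

Let $\alpha_a$ be the probability under $\mathcal D_a$ that the output is $(j_1,\dots,j_T)$.

**Step 1: $\alpha_1\ge0.59$.** A standard Gaussian in $\mathbb R^D$ has norm greater than $2\sqrt D$ with probability at most $e^{-D/2}$. So, except with probability $(k+2)Te^{-D/2}\le0.01$, for all $t$ and $i$,
$$
\|\theta_t\|\le2R,\qquad\|\xi_{t,i}-\theta_t\|\le2\sqrt k,\qquad\Big\|\frac1k\sum_i\xi_{t,i}-\theta_t\Big\|\le2 .
$$
On this event $\|\theta_t+o_t-p_t\|\le1$, no vector is replaced, and the promise holds.

**Step 2: $\alpha_2\ge0.58$.** Take an instance $A',B'\subseteq[h]$ of unique disjointness. The first player pads $A'$ to size $h$ using $\{h+1,\dots,2h\}$. The second pads $B'$ to size $h$ using $\{2h+1,\dots,3h\}$. Both add the element $m$.

For each $t$ they apply a fresh public random permutation of $[m]$ to obtain $A_t,B_t$, and let $j_t$ be the image of $m$. All other inputs are drawn with public coins. The resulting distribution is exactly $\mathcal D_{1+|A'\cap B'|}$.

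The first player simulates the samplers and the second simulates Bob. Both see whether the output is $(j_t)_t$. If $\alpha_1-\alpha_2\ge0.01$, a constant number of repetitions solves unique disjointness with $O(\Lambda)$ bits. This is impossible when $C_2$ is large.

**Step 3: $\alpha_2\le0.57$.** We generate $\mathcal D_2$ in a different way. Given $(A_t,B_t)$, fix a bijection $\iota_t:\mathbb Z_{m/2}\times\{0,1\}\to[m]$ that maps $\{0\}\times\{0,1\}$ onto $A_t\cap B_t$. Draw independent uniform tables $\zeta_t:P\to\mathbb Z_{m/2}$ and $\omega_t:P\to\{0,1\}$, and set
$$
Y_t(p)=\iota_t\big(\zeta_t(p)-\zeta_t(p_t),\ \omega_t(p)\big),\qquad j_t=Y_t(p_t).
$$
This has the right distribution, and a correct output determines every bit $\omega_t(p_t)$.

Fix the protocol's coins and all $A_t,B_t,\zeta_t$. The remaining variables are $\theta=(\theta_t)_t$, the vectors $\xi_i=(\xi_{t,i})_t$, and $\omega$, which is independent of $(\theta,\xi)$.

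Call $(o_t,\zeta_t(p_t))_{t\le T}$ the *advice*. It is a function of $\theta$. Since $m\le e^D$, it takes at most $(21e)^M$ values. For each fixed value of the advice, we get a deterministic protocol in which sampler $i$ holds $\xi_i$ and Bob holds $\omega$.

This protocol has at most $2^\Lambda$ transcripts. The inputs that produce a transcript $\tau$ form a product set $S_1\times\dots\times S_k\times\Omega_\tau$. Given $\theta$, the transcript therefore has probability $\ell_\tau(\theta)\Pr[\Omega_\tau]$, with $\ell_\tau$ as in Lemma 4. Given $\theta$ and $\tau$, the table $\omega$ is uniform on $\Omega_\tau$.

Call $\tau$ *typical for* $\theta$ if $\ell_\tau(\theta)\Pr[\Omega_\tau]\ge2^{-\Lambda}/100$. The actual transcript is typical with probability at least $0.99$.

Call a pair $(t,p)$ *exposed by* $\tau$ if some value of $\omega_t(p)$ has probability greater than $0.54$ in $\Omega_\tau$. If some $(t,p_t)$ is not exposed, the success probability given $\theta$ and $\tau$ is at most $0.54$. By subadditivity of entropy, a typical transcript exposes only $O(\log(1/\Pr[\Omega_\tau]))=O(\Lambda+1)\le e^D$ pairs.

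Let $U_\tau$ be the set of $\theta$ such that all $\|\theta_t\|\le2R$, the transcript $\tau$ is typical for $\theta$, and all $(t,p_t)$ are exposed. A ball of radius $10$ in $\mathbb R^D$ has volume at most $(200\pi e/D)^{D/2}$. Hence
$$\operatorname{vol}(U_\tau)\le\mathcal V:=e^M(200\pi e/D)^{M/2}.$$
For each value of the advice we claim that
$$
\sum_\tau\Pr[\Omega_\tau]\int_{U_\tau}\varphi\ell_\tau\ \le\ \mathcal V\,e^{2M}(2\pi R^2/D)^{-M/2}=(10e^{7/2}/R)^M. \tag{1}
$$

If $k\ge R^4$, then $\Lambda\ge M\ge16$, so $\ell_\tau\ge2^{-\Lambda}/100\ge e^{-\Lambda}$ on $U_\tau$. Now (1) follows from Lemma 4 and $\sum_\tau\Pr[\Omega_\tau]\int\varphi\ell_\tau=1$. If $k<R^4$, there are at most $2^M$ transcripts, and (1) follows from $\varphi\le(2\pi R^2/D)^{-M/2}$.

Summing (1) over the advice shows that $\theta\in U_\tau$, for the actual transcript $\tau$, with probability at most $(210e^{9/2}/R)^M\le0.01$. The other two exceptional events, an atypical transcript and some $\|\theta_t\|>2R$, each have probability at most $0.01$. Thus $\alpha_2\le0.54+0.03$, contradicting Step 2. ∎

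## 3. Turning keys into stationary points

### 3.1 The objective

Choose $e_1,\dots,e_m\in\mathbb R^q$ of norm $3$ and pairwise distance at least $2$, with $q=O(\log m)$. A scaled binary code of relative distance $1/4$ will do. Fix the following smooth functions.

* A nonincreasing $\chi:[0,\infty)\to[0,1]$ with $\chi(v)=\sqrt{1-v}$ for $v\le3/4$ and $\chi(v)=0$ for $v\ge1$.
* A function $\chi_0:[0,\infty)\to[0,1]$ equal to $1$ on $[0,16]$ and to $0$ on $[25,\infty)$.
* A function $\psi:\mathbb R\to[0,1]$ equal to $0$ on $(-\infty,1.2]$ and to $1$ on $[1.8,\infty)$.
* In every dimension, the map $\rho(v)=\varrho(\|v\|)v/\|v\|$. Here $\varrho$ is the identity on $[0,3R]$, is constant on $[4R,\infty)$, and satisfies $0\le\varrho'\le1$. The Jacobian $\rho'(v)$ is symmetric and has norm at most $1$.

Given an input of KEYS, define
$$
\beta_j(u)=\chi(\|u-e_j\|^2),\qquad a_t=\sum_{j\in A_t}\beta_j,\qquad b_t=\sum_{j\in B_t}\beta_j,\qquad E_t(y)=\sum_{p\in P}\chi_0(\|y-p\|^2)\,e_{Y_t(p)} .
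$$
In each sum, the terms vanish outside pairwise disjoint open balls. Consequently $a_t,b_t,E_t,\rho$ and their first two derivatives are bounded in operator norm by universal constants.

We use a large constant $K_1$, a much larger constant $K$, and a small constant $\delta\in(0,1)$. Put
$$
V_t(s,u)=K\Big[\frac{s^2}2-\rho(s)\big(a_t(u)+b_t(u)\big)+\frac{a_t(u)^2+b_t(u)^2}2\Big]+\frac{\|u\|^2}2,
$$
$$
\Gamma_t(y,u)=-K_1\langle\bar X_t,\rho(y)\rangle-\langle E_t(y),\rho(u)\rangle .
$$
No term of $V_t$ involves both $A_t$ and $B_t$. Yet under the promise $a_tb_t=\beta_{j_t}^2$, and so
$$
V_t(s,u)\ \ge\ \frac K2\big(\rho(s)-a_t-b_t\big)^2+\frac{\|u\|^2}2-K\beta_{j_t}(u)^2,\quad\text{with equality if }|s|\le3R. \tag{2}
$$
Thus $V_t$ has a deep well at the correct key and at no other key. The term $\Gamma_t$ leads to this well: it pulls $y$ towards $\bar X_t$, and then pulls $u$ towards $E_t(y)$.

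The variables are $y\in\mathbb R^D$ and $z_t=(s_t,u_t)\in\mathbb R^{1+q}$ for $t\in[T]$. Given scales $r_1\ge\dots\ge r_T>0$, define
$$
\psi_t=\psi(s_t/r_t),\qquad w_t=(1-\psi_t)\prod_{i<t}\psi_i,\qquad\Psi=\sum_tw_t\,r_t^2\,\Gamma_t(y/r_t,u_t/r_t),
$$
$$
F=\frac{K_1}2\|y\|^2+\sum_tr_t^2V_t(z_t/r_t)+\Psi .
$$

### 3.2 Smoothness independent of $T$

**Lemma 5.** Let the $\Gamma_t$ be any smooth functions whose values, gradients and Hessians have norm at most $B$. Then $\|\nabla^2\Psi\|=O(B)$ and $\|\nabla_{z_l}\Psi\|=O(Br_l)$.

*Proof.* Write $g_t=r_t^2\Gamma_t(y/r_t,u_t/r_t)$. Its value, gradient and Hessian are bounded by $Br_t^2$, $Br_t$ and $B$. The weights $w_t$ are nonnegative and sum to at most $1$. This bounds $\nabla_{u_l}\Psi$ and the $(y,u)$ block of the Hessian.

The function $\Psi$ is affine in each $\psi_l$, and $\partial\Psi/\partial\psi_l=\Pi_l\tilde g_l$, where
$$
\Pi_l=\prod_{i<l}\psi_i,\qquad\tilde g_l=-g_l+\sum_{t>l}(1-\psi_t)\Big(\prod_{l<i<t}\psi_i\Big)g_t .
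$$
Since the scales are nonincreasing, $|\tilde g_l|\le2Br_l^2$ and $\|\nabla_{(y,u)}\tilde g_l\|\le2Br_l$. This bounds $\partial_{s_l}\Psi$ and the diagonal entries $\partial_{s_l}^2\Psi$.

For $i<l$ we have $\partial^2\Psi/\partial\psi_i\partial\psi_l=\Pi_{l,i}\tilde g_l$, where $\Pi_{l,i}$ is $\Pi_l$ with the factor $\psi_i$ omitted. Since $1-\psi$ is nonnegative with bounded second derivative, $\psi'^2=O(1-\psi)$. The squares of all remaining Hessian entries therefore sum to at most
$$
O(B^2)\Big[\sum_l(1-\psi_l)\Pi_l+\sum_{i<l}(1-\psi_i)(1-\psi_l)\Pi_{l,i}\Big].
$$
Consider independent trials with success probabilities $\psi_1,\dots,\psi_T$. The two sums are the probabilities of at least one failure and of at least two failures. Each is at most $1$. ∎

### 3.3 Small gradients reveal the keys

In the next two lemmas the promise holds, so $\|\bar X_t\|\le2R+3$. Call stage $l$ *solved* at $x$ if
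$$\beta_{j_l}(u_l/r_l)>1/2\quad\text{and}\quad1.8\le s_l/r_l\le3 .$$
At a solved stage, $e_{j_l}$ is the key vector nearest to $u_l/r_l$, and $\psi_l=1$.

**Lemma 6.** If $\|\nabla F(x)\|\le\delta r_t$, then stages $1,\dots,t$ are solved at $x$.

*Proof.* In this proof, implied constants do not depend on $K_1,K,\delta$. Let $l\le t$ and assume that the earlier stages are solved. Write $(s,u)=z_l/r_l$, $e=e_{j_l}$ and $\beta=\beta_{j_l}$, and drop the index $l$ from $V,a,b$.

We have $\|\nabla F\|\le\delta r_l$, so Lemma 5 gives $\|\nabla V(s,u)\|=O(K_1)$. Since $\partial_sV=K(s-\rho'(s)(a+b))$ and $0\le a+b\le2$, it follows that $|s|\le3$ when $K/K_1$ is large. By (2),
$$
\partial_sV=K(s-a-b),\qquad\nabla_uV=u-K\nabla(\beta^2)-(\partial_sV)\nabla(a+b). \tag{3}
$$
Therefore $|s-a-b|\le0.1$ and $\|u-K\nabla(\beta^2)\|=O(K_1)$.

*Case 1: $\beta(u)\ge1/2$.* Here $\nabla(\beta^2)=-2(u-e)$ and $\|u\|\le4$, so $\|u-e\|=O(K_1/K)$. Thus $\beta(u)\ge0.99$. Since $a+b=2\beta$ at $u$, the stage is solved.

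*Case 2: $\beta(u)<1/2$.* We derive a contradiction. Every key other than $j_l$ lies in at most one of $A_l,B_l$. So $a+b\le1$ at $u$, and $s\le1.1$. Hence $\psi(s)=\psi'(s)=0$, the weight $w_l$ equals $1$, and all other weights vanish. In particular $\partial_{s_l}\Psi=0$, so $|\partial_sV|\le\delta$.

With $\hat y=y/r_l$,
$$
r_l^{-1}\nabla_yF=K_1\big(\hat y-\rho'(\hat y)\bar X_l\big)+O(1).
$$
For large $K_1$ this gives $\|\hat y-\rho'(\hat y)\bar X_l\|\le1$. Then $\|\hat y\|\le2R+4$, so $\rho'(\hat y)=I$ and $\|\hat y-p_l\|\le4$. Consequently $E_l(\hat y)=e$.

The bound on $\nabla_{u_l}F$ and (3) now give, for small $\delta$,
$$
\|u-K\nabla(\beta^2)-\rho'(u)e\|=O(\delta)\le1/2 .
$$
If $\|u\|>4$, then $\nabla(\beta^2)=0$ and the left side exceeds $1$. So $\|u\|\le4$ and $\rho'(u)=I$. The vector $-\nabla(\beta^2)$ is a nonnegative multiple of $u-e$. Hence $\|u-e\|\le1/2$, which contradicts $\beta(u)<1/2$. ∎

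### 3.4 The gap and the PL inequality

**Lemma 7.** Let $H=\max_t\sum_{l\ge t}r_l^2/r_t^2$. Then
$$
F(0)-\inf F\le K\sum_tr_t^2,\qquad F(x)-\inf F\le CH\|\nabla F(x)\|^2\quad\text{for all }x .
$$

*Proof.* For a stage with key vector $e$ and bump $\beta$, let
$$Q(u)=\tfrac12\|u\|^2+K\|u-e\|^2-K.$$
Its minimum $Q_*$ lies in $[-K,\,4.5-K]$ and is the same for every stage. Where $\beta\ge1/2$, the last two terms of (2) equal $Q(u)$.

For large $K$, (2) implies $V_t\ge Q_*$ everywhere, and $V_t\ge Q_*+K/200$ when $s\le1.8$. Indeed, if $\beta<0.95$, then $V_t\ge-0.9025K$. If $\beta\ge0.95$, then $a_t+b_t\ge1.9$, so for $s\le1.8$ the first term of (2) is at least $K/200$.

If $l$ is the first index with $\psi_l<1$, then $\Psi\ge-O(K_1)r_l^2$. The surplus $Kr_l^2/200$ of stage $l$ outweighs this. If there is no such index, $\Psi=0$. Hence
$$F\ge F_*:=Q_*\sum_tr_t^2 .$$
Since $F(0)=0$, the first claim follows. From now on $K_1,K,\delta$ are fixed universal constants.

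Given $x$, let $t$ be the largest index with $\|\nabla F(x)\|\le\delta r_t$, or $t=0$ if there is none. With $r_{T+1}=0$, we have $r_{t+1}\le\|\nabla F\|/\delta$. We bound the parts of $F-F_*$ separately.

*Stages $l\le t$.* They are solved by Lemma 6, so $w_l=0$ and $\nabla_{z_l}\Psi=0$. Locally $V_l=\frac K2(s-2\beta)^2+Q(u)$. By (3), both $|s-2\beta|$ and $\|\nabla Q\|$ are $O(\|\nabla V_l\|)$. Since $Q$ is strongly convex,
$$r_l^2(V_l-Q_*)=O(\|\nabla_{z_l}F\|^2).$$

*Stages $l>t$.* Here $\nabla_{z_l}F=(Ks_l,u_l)+O(r_l)$, so
$$r_l^2(V_l-Q_*)=O(\|z_l\|^2+r_l^2)=O(\|\nabla_{z_l}F\|^2+r_l^2).$$

*The other terms.* We have $|\Psi|=O(r_{t+1}^2)$ and $\nabla_yF=K_1y+O(r_{t+1})$. So $\|y\|^2=O(\|\nabla_yF\|^2+r_{t+1}^2)$.

Adding these bounds gives $F-F_*=O(\|\nabla F\|^2+Hr_{t+1}^2)=O(H\|\nabla F\|^2)$. ∎

## 4. The lower bounds

### 4.1 Blackboard

**Proposition 8.** For (S), assume $N\ge C_0\sqrt n$. For (PL), assume $\kappa\ge C_0\sqrt n$ and $\Delta/\varepsilon\ge\kappa^2$. If $d\ge C_0(N/\sqrt n)\log(nd)$, then every blackboard protocol with success probability $3/5$ uses $\Omega(\sqrt n\,dN)$ bits.

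*Proof.* Take $k=\lfloor n/2\rfloor$, $D=\lfloor d/2\rfloor$, and $T=\Theta(N/\sqrt n)$ as specified below. For large $C_0$, Proposition 3 applies, $q=O(\log(nd))$, and $D+T(q+1)\le d$. The objective ignores any remaining coordinates.

By construction,
$$F=F^0+F^A+F^{B,Y}+\frac1k\sum_{i=1}^kF^{X_i}.$$
Here $F^0$ is a fixed quadratic, and each other term depends only on the indicated input. By Lemma 5 and the block structure of $\sum_tr_t^2V_t(z_t/r_t)$, the first three terms are $O(1)$-smooth, and each $F^{X_i}$ is $O(\sqrt k)$-smooth. Under the promise, $F$ itself is $O(1)$-smooth. Put
$$
F_i=F^0+\frac nk(F^A+F^{X_i})\quad(i\le k),\qquad F_i=F^0+\frac n{n-k}F^{B,Y}\quad(i>k).
$$
These functions average to $F$ and are $L_0$-smooth with $L_0=C_3\sqrt n$. Give agent $i$ the function $f_i=(L/L_0)F_i$. Sampler $i$ can simulate agent $i\le k$, and Bob can simulate all the others.

*Parameters for (S).* Take
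$$r_t=\frac{\varepsilon L_0}{\delta L},\qquad T=\Big\lfloor\frac{\delta^2N}{KL_0}\Big\rfloor .$$
Lemma 7 gives $f(0)-f^*\le\Delta$. A correct output satisfies $\|\nabla F(\hat x)\|\le\delta r_T$.

*Parameters for (PL).* Let $h=c_1\kappa/\sqrt n$ with $c_1$ small. Then $h\ge1$ when $C_0$ is large. Take
$$
r_t^2=\frac{\Delta L_0}{2KhL}\,e^{-(t-1)/h},\qquad T=\Big\lceil\frac h2\ln\frac\Delta\varepsilon\Big\rceil .
$$
Then $H\le2h$. Lemma 7 gives $f(0)-f^*\le\Delta$ and, for small $c_1$,
$$\|\nabla f\|^2\ge\frac{L}{2ChL_0}(f-f^*)\ge2\mu(f-f^*).$$
Since $F$ is $O(1)$-smooth, a correct output satisfies
$$\|\nabla F(\hat x)\|^2=O(\varepsilon L_0/L)=O(hr_1^2\varepsilon/\Delta).$$
Moreover $r_T^2\ge r_1^2\sqrt{\varepsilon/\Delta}$ and $h\sqrt{\varepsilon/\Delta}\le h/\kappa\le c_1$. So again $\|\nabla F(\hat x)\|\le\delta r_T$.

In both cases, Lemma 6 lets the output agent read all the keys from $\hat x$. Writing them on the board takes $T\lceil\log m\rceil\le kDT/(2R^4)$ bits. By Proposition 3, the optimization protocol must use at least $kDT/(2R^4)=\Omega(\sqrt n\,dN)$ bits. ∎

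### 4.2 Networks

We average over cuts, in the spirit of [18]. Let $S_1,\dots,S_k$ and $r,s$ attain $W(G)$. For an integer $0\le a<r/2$, let $U_j(a)$ be the set of vertices within distance $a$ of $S_j$. For fixed $a$ these sets are disjoint. For the largest $a$, each has at least $r/2$ vertices, so $rk\le2n$.

Put $\gamma=ks/n\le1$. Since $W(G)=r\sqrt k\,\gamma\ge\sqrt n$,
$$\gamma/\sqrt k\ge1/(2\sqrt n). \tag{4}$$

Consider a $k$-agent instance $g_1,\dots,g_k$ with smoothness $L$, gap $\Delta/\gamma$, accuracy $\varepsilon/\gamma$ and, for (PL), constant $\mu/\gamma$. Its value of $N$ is $\gamma N$, and its condition number is $\gamma\kappa$. By (4) and the hypotheses of Theorem 2, Proposition 8 applies to it.

Give $g_j$ to every vertex of $S_j$, and give $0$ to all other vertices. The average is $\gamma\cdot\frac1k\sum_jg_j$. This is a valid network instance with the same solutions.

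Given a network protocol of cost $\mathsf B$, choose $a$ uniformly with public coins. Player $j$ simulates $U_j(a)$, and player $1$ also simulates all remaining vertices. Only packets between different players go on the board. An edge leaves one of the sets $U_j(a)$ for at most two values of $a$. So these packets have expected total cost at most $4\mathsf B/r$.

In its turn, a player runs its vertices until all are waiting or halted, and then writes an end marker. After one initial turn each, a player takes a turn only when a new packet is addressed to it. The expected cost is thus $O(k+\mathsf B/r)$.

Stopping at $15$ times this bound leaves success probability at least $2/3-1/15=3/5$. Proposition 8 gives
$$k+\mathsf B/r=\Omega(\sqrt k\,d\gamma N).$$
By (4) and (H), the term $k$ is negligible. Hence $\mathsf B=\Omega(W(G)\,dN)$. ∎

## 5. The upper bounds

We use recursive gradient estimation as in SPIDER [19], arranged on dyadic intervals as in [20].

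Let $\mathcal L_\lambda=(\lambda/\sqrt d)\mathbb Z^d$. Let $\mathcal Q_\lambda(v)$ be the unbiased random rounding of each coordinate of $v$ to this lattice, always with fresh coins. Then $\|\mathcal Q_\lambda(v)-v\|\le\lambda$. By a volume count, a point of $\mathcal L_\lambda$ of norm at most $B\lambda$ can be encoded in $O(d\log(2+B))$ bits. Since $d\ge\log n$, addresses cost only a constant factor.

### 5.1 The algorithm for (S)

One agent, the *root*, maintains $x_t$ and an estimate $g_t$ of $\nabla f(x_t)$. Let $\eta=\varepsilon/L$ and $x_0=0$. The step $x_{t+1}-x_t$ is the point of $\mathcal L_{\eta/2}$ nearest to $-\eta g_t/\|g_t\|$, with $0/0=0$. The rounding error is at most $\eta/4$, so smoothness gives
$$
f(x_{t+1})\le f(x_t)-\tfrac34\eta\|\nabla f(x_t)\|+2\eta\|g_t-\nabla f(x_t)\|+\eta\varepsilon .
$$
Suppose $\mathbb E\|g_t-\nabla f(x_t)\|^2=O(\varepsilon^2)$ for every $t$. Summing over $\lceil N\rceil$ steps shows that a uniformly random iterate has expected gradient norm $O(\varepsilon)$. Running with $c\varepsilon$ in place of $\varepsilon$ then gives a point with gradient norm at most $\varepsilon/2$, with probability at least $2/3$.

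It remains to build the estimates. Let $\tau$ be the power of two in $[\sqrt n,2\sqrt n)$.

* **Refresh.** When $\tau\mid t$, agent $i$ forms $h_i=\mathcal Q_{\sqrt n\varepsilon}(\nabla f_i(x_t))$, and the root learns $\frac1n\sum_ih_i$. This estimate is unbiased, with variance at most $\varepsilon^2$.
* **Level $\ell$,** for $0\le\ell<\log\tau$. When $t>0$ and $2^\ell\mid t$, public coins make each agent $i$ *active* independently with probability $\pi_{\ell,i}$. The root learns
$$
\sum_{i\text{ active}}\frac{\mathcal Q_{2^{\ell+1}\varepsilon}\big(\nabla f_i(x_t)-\nabla f_i(x_{t-2^\ell})\big)}{n\pi_{\ell,i}} .
$$
Each gradient difference has norm at most $2^{\ell+1}\varepsilon$. So this is an unbiased estimate of $\nabla f(x_t)-\nabla f(x_{t-2^\ell})$, with variance at most $16\cdot4^\ell\varepsilon^2\sum_i(n^2\pi_{\ell,i})^{-1}$.

The time since the last refresh splits into dyadic intervals of distinct lengths. Let $g_t$ be the last refresh estimate plus the estimates for these intervals. Their errors are martingale differences. So the required error bound holds whenever
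$$
\sum_\ell4^\ell\sum_i\frac1{n^2\pi_{\ell,i}}=O(1). \tag{5}
$$

**Cost of later refreshes.** Between refreshes, $h_i$ changes by a lattice vector of norm $O(\sqrt n\varepsilon)$, which takes $O(d)$ bits. On the blackboard this costs $O(\sqrt n\,d)$ per step on average. In a network, the root broadcasts $x_t-x_{t-\tau}$ along a spanning tree, and the changes are added exactly along that tree. This takes $O(d\log n)$ bits per edge, or $O(\sqrt n\,d\log n)$ per step.

**The first refresh.** The individual gradients at $0$ may be arbitrarily large, so we use modular arithmetic (compare [22]). Since $\|\nabla f(0)\|\le\sqrt{2L\Delta}$, the sum $\sum_ih_i$ lies in a known ball containing $(nN)^{O(d)}$ lattice points.

Take a prime $p=(nN)^{O(d)}$ larger than the square of this number and than all coordinate differences, in lattice units, within the ball. A random linear form modulo $p$ is injective on these points with positive probability. Fix such a form. The agents add its values on the $h_i$ modulo $p$, and the root recovers the sum. The cost is $O(nd\log(nN))$, which is $O(\sqrt n\,dN)$ under (H).

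### 5.2 Choosing the sampling probabilities

**Blackboard.** Take $\pi_{\ell,i}=2^{3\ell/2}n^{-3/4}\le1$. The sum in (5) is $\sum_\ell2^{\ell/2}n^{-1/4}=O(1)$. The root writes each step, and each active agent writes its rounded difference, with $O(d)$ bits. The expected cost per step is
$$O\Big(d\sum_\ell2^{\ell/2}n^{1/4}\Big)=O(\sqrt n\,d).$$

**Any network, $O(nd)$ bits per step.** Take $\pi_{\ell,i}=\min\{1,8^\ell/n\}$. The sum in (5) is at most $\sum_\ell(4^\ell/n+2^{-\ell})=O(1)$. Broadcast every step along a spanning tree, and add the rounded differences exactly along that tree. If $a$ agents are active, this takes $O(d\log(2+a))$ bits per edge, whose expectation is $O(d(\ell+1))$. The expected cost per step is $O(nd\sum_\ell(\ell+1)2^{-\ell})=O(nd)$.

**Any network, $O(W(G)\,d\log^8n)$ bits per step.** This uses the following lemma.

**Lemma 9.** There is a choice of root with the following property. For every $b\ge1$ there are probabilities $\pi_i\in[n^{-2},1]$, all powers of $1/2$, such that
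$$\sum_i\frac1{n^2\pi_i}\le\frac1n+\frac{O(\log^2n)}b,$$
and the active agents can be joined to the root by a tree with $O(\sqrt b\,W(G)\log^4n)$ edges in expectation.

Apply the lemma at level $\ell$ with $b=4^\ell\log^3n$. Then (5) holds. The root sends the two relevant iterates down the tree, as offsets from the last refresh point. The agents add their rounded differences, multiplied by the integers $1/\pi_i$, up the tree. Every message has $O(d\log n)$ bits. Level $\ell$ runs once every $2^\ell$ steps, and there are $O(\log n)$ levels. The expected cost per step is therefore $O(W(G)\,d\log^{7.5}n)$.

*Proof of Lemma 9.* Let $\sigma=4\lceil\log n\rceil+5$. We build nested partitions of the vertices into *clusters* with two properties:

* every level-$j$ cluster has diameter at most $\sigma^{j+1}$ in $G$;
* every cluster has a *core* containing at least half its vertices, and distinct level-$j$ cores are at distance at least $\sigma^j$.

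Level $0$ consists of singletons. We build level $j$ by ball growing [21]. Call two level-$(j-1)$ clusters adjacent if their distance is at most $\sigma^j$. Pick an unused cluster, and let $B_i$ be the union of the clusters reachable from it in at most $i$ steps through unused clusters.

Some $i\le\log n$ satisfies $|B_{i+1}|\le2|B_i|$. Make $B_{i+1}$ a new cluster with core $B_i$, mark its members used, and repeat. The new cluster has diameter at most $(4i+5)\sigma^j$. Its core is at distance more than $\sigma^j$ from everything still unused. After $O(\log n)$ levels a single cluster remains.

A singleton represents itself. Every other cluster chooses a largest child and inherits that child's representative. Its other children are called *light*. The representative of the top cluster is the root.

Group the light clusters into $O(\log^2n)$ *classes*, by level and by the dyadic interval $[2^a,2^{a+1})$ containing their size. Suppose a class at level $j$ has $k$ clusters containing $\nu n$ vertices in total. We claim that
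$$\sigma^j\sqrt k\,\nu\le4W(G). \tag{6}$$
If $k\ge2$, the cores show that $W(G)\ge\sigma^jk^{3/2}2^{a-1}/n$. Since $\nu n\le k2^{a+1}$, this gives (6). If $k=1$, use the cores of the cluster and of its chosen sibling, which is at least as large.

Let $\nu_i$ be the least $\nu$ among the classes that contain agent $i$, with $\nu_i=1$ for the root. Let $\pi_i$ be $\min\{1,b\nu_i/n\}$, rounded up to a power of $1/2$. The agents whose minimum is attained by a given class contribute at most $1$ to $\sum_i1/(n\nu_i)$. This proves the first assertion.

Join each active agent to the root through the representatives of its ancestors. A light level-$j$ cluster that contains an active agent contributes a path of length at most $\sigma^{j+2}$. Other clusters contribute nothing. In a class with parameters $k,\nu$, the expected number of contributing clusters is at most
$$\min\{k,\ 2b\nu^2\}\le\sqrt{2bk}\,\nu .$$
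By (6), each class contributes $O(\sigma^2\sqrt b\,W(G))$ edges in expectation. Summing over the classes proves the second assertion. ∎

### 5.3 Verification, restarts and worst-case cost

A candidate $\hat x$ is a lattice point at distance $O(N\eta)$ from the start, so $\|\nabla f(\hat x)\|=O(N\varepsilon)$. The root broadcasts it. The modular summation above, applied to $\mathcal Q_{\varepsilon/4}(\nabla f_i(\hat x))$, then computes $\nabla f(\hat x)$ to within $\varepsilon/4$. Both operations cost $O(nd\log(nN))$ bits.

The root accepts if the computed norm is at most $3\varepsilon/4$. Otherwise it announces a new attempt. An accepted point is always correct, and the expected number of attempts is $O(1)$. This solves (S) with the claimed cost in expectation.

For (PL), suppose the current point has gap at most $\Delta'$. Solve (S) from this point with accuracy $\sqrt{\mu\Delta'}$. This subproblem has $N=\kappa$, and the PL inequality shows that its solution has gap at most $\Delta'/2$. So $\lceil\log(\Delta/\varepsilon)\rceil$ phases solve (PL) with the claimed expected cost.

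Finally, all message lengths are determined by the public coins and the root's announcements. Every agent can therefore track the total cost and stop at three times the bound on its expectation. By Markov's inequality, the success probability is at least $2/3$. Together with Section 4, this proves Theorems 1 and 2. ∎
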